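\documentclass[a4paper,11pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\CH}{\mathcal H}
\newcommand{\CX}{\mathcal X}
\newcommand{\CD}{\mathcal D}
\newcommand{\CP}{\mathcal P}
\newcommand{\CR}{\mathcal R}
\newcommand{\CT}{\mathcal T}
\newcommand{\CM}{\mathcal M}
\newcommand{\FF}{\mathscr F}
\newcommand{\LL}{\mathscr L}
\newcommand{\bN}{\mathbf N}
\newcommand{\sh}{\mathsf h}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Tr}{\operatorname{Tr}}
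\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dett}{\operatorname{det}_2}

\title{Precise Laplace asymptotics and sharp large deviations for subcritical singular SPDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove small-noise expansions to all orders, both for Laplace functionals and for probabilities of rare events, for the BPHZ solutions of subcritical singular SPDEs with Gaussian noise. This covers $\Phi^4_3$, the generalised KPZ equation and gPAM in dimensions two and three. Up to an exponentially smaller error, both quantities turn out to be finite-dimensional Laplace integrals with a smooth amplitude. For analytic data, this yields a complete expansion with no uniqueness or non-degeneracy assumption on the minimisers. At a non-degenerate minimiser we identify the constant coefficient as a renormalised determinant that involves only the counterterms with two noises. The method also gives complete short-time expansions for both tails of the KPZ equation on the line.
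\end{abstract}

\tableofcontents

\section{Introduction}

Let $\hat u^\eps$ be the renormalised solution to the two-dimensional generalised Parabolic Anderson Model (gPAM) with noise intensity $\eps$ and explosion time $T^\eps$. Friz and Klose~\cite{FK} expanded
\begin{equation}\label{eq:J}
J(\eps):=\E\Big[\exp\Big(-\frac{F(\hat u^\eps)}{\eps^2}\Big)\mathbf 1_{T^\eps>T}\Big]
\end{equation}
to arbitrary order as $\eps\to0$, assuming that the phase functional has a unique, non-degenerate minimiser. Klose~\cite{Klo} then expressed the constant coefficient through a Carleman--Fredholm determinant. Three questions remain. Does the same hold for every subcritical equation? What happens if the minimiser is degenerate or not unique, which for a nonlinear PDE can rarely be excluded? And can one treat the \emph{probability} of a rare event? This article answers all three.

Let $\xi$ be a centred stationary Gaussian noise on $\R\times\T^d$ with Cameron--Martin space $\CH$. A subscript $\delta$ on a distribution denotes convolution with a fixed smooth, compactly supported mollifier at scale $\delta$. We consider a subcritical system
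\begin{equation}\label{eq:spde}
(\partial_t-\mathcal L)u=\mathcal N(u,\nabla u,\dots;\eps\xi_\delta)+\sum_\tau\eps^{[\tau]}c_\delta(\tau)\Upsilon_\tau(u,\nabla u,\dots)
\end{equation}
with smooth nonlinearity. The sum is the BPHZ counterterm, and $[\tau]$ is the number of noises in the tree $\tau$. We assume only that the usual local solution theory \cite{Hai,BHZ,CH,BCCH} applies; Section~\ref{sec:class} states exactly what we take from it. From now on, $\hat u^\eps$ is the limit of the solutions as $\delta\to0$. We fix $T>0$ and, on $\{T^\eps>T\}$, regard $\hat u^\eps$ as an element of a Banach space $\CX$ such as $C([0,T];\mathcal C^\eta(\T^d))$.

For $h\in\CH$, let $w_{\delta,h}$ solve \eqref{eq:spde} with $h_\delta$ in place of $\eps\xi_\delta$ and without counterterm, and let $w_h$ be its limit as $\delta\to0$. Set
\[
\FF(h):=F(w_h)+\tfrac12\|h\|^2,\qquad m:=\inf\FF,\qquad K:=\{\FF=m\},
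\]
with $\FF(h)=\infty$ if $w_h$ explodes by time $T$. Our hypotheses are:
\begin{enumerate}[label=(H\arabic*)]
\item $F:\CX\to\R$ is continuous and bounded below.
\item $m<\infty$, and $w_h$ does not explode by time $T$ if $\frac12\|h\|^2\le m-\inf F$.
\item $F$ is $C^\infty$ with bounded derivatives on a neighbourhood of $\{w_h:h\in K\}$.
\end{enumerate}
Hypothesis (H2) is automatic if the deterministic equation is globally well-posed. We say that \emph{the data are analytic} if the nonlinearity is real analytic and $F$ is real analytic on the neighbourhood in (H3).

\paragraph*{Main results.}
Let $A$ and $A_\delta$ be the Hessians of $F(w_\bullet)$ and $F(w_{\delta,\bullet})$ at a point $h$. Replace $\eps\xi_\delta$ by $h_\delta$ in \eqref{eq:spde} but keep the counterterm, and let $z_\delta$ be the derivative of the solution with respect to $\eps^2$ at $\eps=0$. Proposition~\ref{prop:trace} shows that $A$ is Hilbert--Schmidt, that $A_\delta$ is trace class, and that the \emph{renormalised trace}
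\begin{equation}\label{eq:Lambda}
\Lambda_F(h):=\lim_{\delta\to0}\big(\Tr A_\delta+2\,DF(w_{\delta,h})z_\delta\big)
\end{equation}
exists.

\begin{theorem}\label{thm:nondeg}
Assume \textup{(H1)--(H3)}, that $K=\{\sh\}$, and that $\Id+A>0$ at $\sh$. Then
\[
J(\eps)\sim e^{-m/\eps^2}\sum_{j\ge0}a_j\eps^{2j},
\]
where
\begin{equation}\label{eq:a0}
a_0=e^{-\frac12\Lambda_F(\sh)}\dett(\Id+A)^{-1/2}
=\lim_{\delta\to0}e^{-DF(w_{\delta,\sh})z_\delta}\det(\Id+A_\delta)^{-1/2}.
\end{equation}
If the data are analytic, there are $C,c,c'>0$ such that $|a_j|\le C^{j+1}j!$ and
\begin{equation}\label{eq:gevrey}
e^{m/\eps^2}J(\eps)=\sum_{j\le c/\eps^2}a_j\eps^{2j}+O(e^{-c'/\eps^2}).
\end{equation}
\end{theorem}

The second theorem is the core of the article. It makes no assumption on the structure of $K$.

\begin{theorem}\label{thm:reduction}
Assume \textup{(H1)--(H3)}. There are $c>0$, a manifold $O$ of finite dimension $n$, a smooth function $I:O\to\R$ with minimum $m$, and $\alpha\in C^\infty(O\times(-\eps_0,\eps_0))$ such that
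\begin{equation}\label{eq:reduction}
J(\eps)=\eps^{-n}\int_O\alpha(x,\eps)\,e^{-I(x)/\eps^2}\,dx+O\big(e^{-(m+c)/\eps^2}\big).
\end{equation}
The amplitude $\alpha$ is non-negative, even in $\eps$, and vanishes for $x$ outside a compact set, and $\alpha(\cdot,0)>0$ on $\{I=m\}$.

If the data are analytic, there are a rational $\nu\ge0$, an integer $q\ge1$ and polynomials $\pi_j$ of degree less than $n$, with $\pi_0\neq0$, such that
\begin{equation}\label{eq:general}
J(\eps)\sim e^{-m/\eps^2}\,\eps^{-\nu}\sum_{j\ge0}\eps^{j/q}\,\pi_j(\log\eps).
\end{equation}
\end{theorem}

We turn to rare events. Let $f:\CX\to\R$ be $C^\infty$ with derivatives bounded on bounded sets. For a level $a>f(w_0)$, we now set
\[
p(\eps):=\P\big(T^\eps>T,\ f(\hat u^\eps)\ge a\big),\qquad m:=\inf\{\tfrac12\|h\|^2:f(w_h)\ge a\},
\]
and write $K$ for the set of minimisers. The level is \emph{admissible} if $m<\infty$ and $w_h$ does not explode by time $T$ when $\frac12\|h\|^2\le m$. It is \emph{non-critical} if, in addition, the gradient of $f(w_\bullet)$ does not vanish on $K$. Each $h\in K$ then equals $\lambda$ times this gradient, for some $\lambda>0$.

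\begin{theorem}\label{thm:tails}
\begin{enumerate}[label=\textup{(\roman*)}]
\item Lebesgue-almost every admissible level is non-critical.
\item At a non-critical level, all conclusions of Theorem~\ref{thm:reduction} hold with $\eps^{-1}p(\eps)$ in place of $J(\eps)$, analyticity now being required of $f$.
\item Suppose moreover that $K=\{\sh\}$. Let $e=\sh/\|\sh\|$, let $A$ be the Hessian of $f(w_\bullet)$ at $\sh$, and let $A'$ be its compression to $e^\perp$. If $\Id-\lambda A'>0$, then
\begin{equation}\label{eq:b0}
p(\eps)\sim\eps\,e^{-m/\eps^2}\sum_{j\ge0}b_j\eps^{2j},\qquad
b_0=\frac{\exp\big(\frac\lambda2(\Lambda_f(\sh)-A[e,e])\big)}{\sqrt{2\pi}\,\|\sh\|\,\dett(\Id-\lambda A')^{1/2}}.
\end{equation}
\end{enumerate}
\end{theorem}

In the following two cases no hypothesis is left to check. The second is posed on the whole line and follows from the abstract form in which we prove Theorem~\ref{thm:tails}.

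\begin{corollary}\label{cor:examples}
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $\hat u^\eps$ be the renormalised solution to $(\partial_t-\Delta)u=-u^3+\eps\xi$ on $\T^3$, with space-time white noise and a smooth initial condition. For every smooth $\varphi\ne0$ and every $a>\langle w_0(T),\varphi\rangle$, the quantity $\eps^{-1}\P(\langle\hat u^\eps(T),\varphi\rangle\ge a)$ has an expansion of the form \eqref{eq:general}.
\item Let $\mathsf Z$ be the It\^o solution to $\partial_t\mathsf Z=\frac12\partial_x^2\mathsf Z+\mathsf Z\xi$ on $\R$. Start it from $1$, from $\delta_0$, or from $e^{W}$ with $W$ an independent two-sided Brownian motion. Let $\mathfrak h_t=\log\mathsf Z(t,0)$ be the KPZ height, with $\frac12\log(2\pi t)$ added in the second case. For every $a<0$ there are $m,b_0>0$ and $b_j\in\R$ such that
\[
\P(\mathfrak h_t\le a)\sim t^{1/4}e^{-m/\sqrt t}\sum_{j\ge0}b_jt^{j/2}\qquad\text{as }t\to0.
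\]
For every $a>0$, the quantity $t^{-1/4}\P(\mathfrak h_t\ge a)$ has an expansion \eqref{eq:general} in $\eps=t^{1/4}$.
\end{enumerate}
\end{corollary}

\begin{remark}
Formula \eqref{eq:a0} is deterministic, and only trees with $[\tau]=2$ contribute to $z_\delta$. For $\Phi^4_3$, the counterterm is $(3\eps^2c_\delta^{(1)}-9\eps^4c^{(2)}_\delta)u$ and
\[
(\partial_t-\Delta+3w_{\delta,h}^2)z_\delta=3c^{(1)}_\delta w_{\delta,h},\qquad z_\delta(0)=0.
\]
The logarithmic divergence $c_\delta^{(2)}$ is thus invisible in $a_0$ and $b_0$. For gPAM, $\Lambda_F(\sh)$ is the exponent written as $\Tr(A-\tilde A)+\lambda$ in \cite{Klo}. Our formula needs no additional spatial regularity of $\sh$ or of the initial condition.
\end{remark}

\begin{remark}
Unlike \cite{FK,Klo}, we take the data to be $C^\infty$ and do not count derivatives. We also do not compute $\nu$ in the degenerate case: it depends on the singularities of $I$ along $\{I=m\}$.
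\end{remark}

\paragraph*{Previous work.}
The following results are closest to ours.
\begin{itemize}
\item For smooth functionals of a Gaussian vector, Ellis and Rosen~\cite{ER} treat degenerate minimisers by splitting off finitely many directions. Kusuoka and Stroock~\cite{KS1,KS2} develop the Laplace method, including degenerate extrema, for Wiener functionals controlled in Malliavin--Sobolev norms. Definition~\ref{def:regular} below is a local, pathwise relative of their regularity condition.
\item For diffusions, see Azencott~\cite{Aze} and Ben Arous~\cite{BA}. For rough differential equations, see Inahama and Kawabi~\cite{IK} and Inahama~\cite{Ina}, and for rough volatility, Friz, Gassiat and Pigato~\cite{FGP}.
\item For singular SPDEs, large deviations on the logarithmic scale are due to Hairer and Weber~\cite{HW}, and expansions for gPAM to \cite{FK,Klo}. In \cite{FK} an adaptation to other equations is outlined; to our knowledge it has not been carried out. Low-temperature asymptotics for the $\Phi^4$ \emph{measures} are obtained in \cite{GST,BL}.
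\item The constant in \eqref{eq:b0} is a renormalised version of Breitung's formula~\cite{Bre}. Infinite-dimensional versions of that formula are used in rare event computations by Schorlepp and coauthors \cite{STGS,SG}, with a Carleman--Fredholm determinant in \cite{SG}.
\item For KPZ at short times, Lin and Tsai~\cite{LT} proved the large deviation principle. For narrow wedge data, finer asymptotics have been derived from the exact determinantal formula \cite{KLP,CCR}. For Brownian data, the minimiser is predicted to bifurcate at a critical level \cite{JKM}; Corollary~\ref{cor:examples} does not exclude that level.
\end{itemize}

\paragraph*{Our contribution.}
The proofs in \cite{FK,Klo} use extension and translation operators that are continuous on the whole space of gPAM models \cite{CFG}. We do not know of such operators in general. Malliavin--Sobolev bounds are not available either, since solutions may explode. We avoid both as follows.
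\begin{itemize}
\item On one compact set of noises $\omega$, of probability greater than $\frac12$, the solution driven by $s\omega+h$ is smooth in $(s,h)\in\R\times\CH$ with uniform bounds. Here we control Cameron--Martin directions by independent copies of the noise, an idea of Sch\"onbauer~\cite{Sch}.
\item By Borell's inequality, almost every noise is a Cameron--Martin shift of a point of this set, and the size of the shift has a Gaussian tail with the \emph{sharp} constant. This device is known from integrability estimates for rough paths \cite{FO,CLL}. Here it replaces both the large deviation principle and the Fernique estimate for models.
\item In all but finitely many directions the phase is uniformly convex. We integrate these directions out at fixed $\eps$, and all of the renormalisation ends up in the smooth amplitude $\alpha$.
\end{itemize}

\paragraph*{Structure of the article.}
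Section~\ref{sec:regularity} proves smoothness in $(s,h)$, and Section~\ref{sec:hessian} identifies the renormalised trace. Section~\ref{sec:reduction} is purely Gaussian and contains the proofs of Theorems~\ref{thm:nondeg}--\ref{thm:tails}. Corollary~\ref{cor:examples} is proved in Section~\ref{sec:examples}. Appendix~\ref{app:tech} contains constructions on regularity structures, and Appendix~\ref{app:background} lists the classical results that we use.

\paragraph*{Notational conventions.}
\begin{itemize}
\item The symbol $\sim$ denotes an asymptotic expansion: after division by the exponential factor, sufficiently long partial sums have error $O(\eps^N)$ for any given $N$.
\item The law $\mu$ of $\xi$ is realised on a separable Banach space $B$ of distributions. We write $\xi(h)$ for the Wiener integral and $I_n$ for the multiple Wiener--It\^o integrals.
\item Symmetric bilinear forms on $\CH$ are identified with operators, and $\Tr_E$ is the trace over a finite-dimensional subspace $E$.
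\item A map on a ball of $\CH$ is \emph{weakly continuous} if it sends weakly convergent sequences to strongly convergent ones.
\end{itemize}

\section{Regularity in Cameron--Martin directions}\label{sec:regularity}

The following definition isolates what the Laplace method needs from the equation. One should think of $u(s,\omega,h)$ as the solution driven by $s\omega+h$, renormalised as for noise intensity $s$. The value $\infty$ stands for explosion.

\begin{definition}\label{def:regular}
Let $\Omega_0=-\Omega_0\subset B$ be compact with $\mu(\Omega_0)>\frac12$, and let $\Omega=\Omega_0+\CH$. A Borel map $u:\R\times\Omega\times\CH\to\CX\cup\{\infty\}$ is a \emph{regular family of radius $r$} if, for some $s_0>0$:
\begin{enumerate}[label=(\alph*)]
\item $u(s,\omega+k,h)=u(s,\omega,h+sk)$ for all $k\in\CH$, and $u(-s,-\omega,h)=u(s,\omega,h)$.
\item For $\omega\in\Omega_0$, the map $(s,h)\mapsto u(s,\omega,h)$ is $\CX$-valued and $C^\infty$ on $\{|s|<s_0,\ \|h\|<r\}$. Its $j$-th derivative is bounded there by a constant $C_j$ independent of $\omega$.
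\item On $\{\|h\|<r\}$, the map $w_h:=u(0,\omega,h)$ is independent of $\omega$ and weakly continuous.
\end{enumerate}
The family is \emph{analytic} if one can take $C_j=C^{j+1}j!$.
\end{definition}

The set $\Omega$ has full measure by \eqref{eq:borell}. The aim of this section is the following result.

\begin{theorem}\label{thm:regular}
Suppose that $w_h$ does not explode by time $T$ for $\|h\|\le r_0$. Then there is a regular family of some radius $r>r_0$ such that $\hat u^\eps=u(\eps,\xi,0)$ almost surely, for each $\eps$. It is analytic if the nonlinearity is.
\end{theorem}

\subsection{The class of equations}\label{sec:class}

Let $\CT$ be the reduced regularity structure that \cite{BHZ} associate with the equation. We truncate it at a large degree, so that each tree contains at most $N_*$ noise symbols $\Xi$. Let $\CT_n$ be the structure in which each noise symbol may carry any of the \emph{colours} $0,\dots,n$; the symbols $\Xi^0,\dots,\Xi^n$ all have the degree of $\Xi$. For smooth functions $\zeta$, one per colour, and a character $\ell$ in the renormalisation group, $Z(\zeta,\ell)$ is the canonical model renormalised by $\ell$. We write $\CM$ for the closure of these models on $\CT$.

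Model norms are taken over a fixed compact neighbourhood of $[0,T]\times\T^d$. If the initial condition requires it, as for $\Phi^4_3$, they include the $C_t\mathcal C^\eta$-norm of the stochastic convolution \cite[Sec.~9.4]{Hai}. We call a modelled distribution \emph{explicit} if it is bounded on bounded sets of models and is built from noise symbols, polynomials and the initial condition by finitely many linear combinations, products, derivatives, integrations and harmonic extensions. The standing assumptions are as follows.

\begin{enumerate}[label=(S\arabic*)]
\item The equation is posed in $\CD=\CD^{\gamma,\eta}((0,T]\times\T^d)$ as
\begin{equation}\label{eq:fp}
U=\CP\bN(U)+Y_0,\qquad\bN(U)=\sum_{i\ge1}\mathbf g_i(U)\,M_i(U)\,Y_i.
\end{equation}
The sum is finite and the $Y_i$ are explicit. Each $M_i$ is a monomial in the components of $U$ and their derivatives, and $\mathbf g_i$ lifts a smooth function $g_i$ of the function-like ones among these. The exponents may depend on the component. They are such that the rules for products, compositions and derivatives \cite[Props.~6.12, 6.13, 6.15]{Hai} place each summand in a space $\bar\CD=\CD^{\bar\gamma,\bar\eta}$, $\bar\gamma>0$, on which \cite[Thm.~7.1, Lem.~7.3]{Hai} give
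\begin{equation}\label{eq:schauder}
\|\CP V\|_{\gamma+\kappa,\eta;t}\le C\,t^\kappa\,\|V\|_{\bar\gamma,\bar\eta;t},\qquad0<t\le T,
\end{equation}
for some $\kappa>0$. Here $\CP$ is abstract integration from time $0$, the index $t$ restricts a norm to times in $(0,t]$, and $C$ is uniform on bounded sets of models.
\item The set $\CM_T\subset\CM$ of models with explosion time greater than $T$ is open. On it, the fixed point $U$ is locally bounded in $\CD$, and the solution $\Phi(Z)=\CR\CP\bN(U)+\CR Y\in\CX$ is continuous. Here $\CR$ is the reconstruction operator and $Y$ is explicit. Both $\CR Y\in\CX$ and $\CR\CP:\bar\CD\to\CX$ are bounded on bounded sets of models, coloured or not. For smooth $\zeta$, $\Phi(Z(\zeta,\ell))$ is the classical solution with noise $\zeta$ and the counterterm given by $\ell$.
\item For independent copies $\xi^0,\dots,\xi^{N_*}$ of $\xi$, the BPHZ models $Z'_\delta$ of $(\xi^0_\delta,\dots,\xi^{N_*}_\delta)$ on $\CT_{N_*}$ converge in $L^2$ to a model $Z'_0$.
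\end{enumerate}

This is the form in which subcritical equations are solved. For (S1) and (S2), see \cite[Thm.~7.8, Prop.~7.11, Cor.~7.12]{Hai} and \cite[Sec.~5]{BCCH}. Usually $Y=Y_0$. For equations such as $\Phi^4_{4-\kappa}$, $U$ is the remainder in the generalised Da Prato--Debussche ansatz of \cite{BCCH}, $Y-Y_0$ is the stationary part, and the initial condition is understood as in that article. Statement (S3) is the BPHZ theorem \cite{CH,HS}. Its hypotheses concern degrees of trees and bounds on the covariance, so they are not affected by taking independent copies.

For example, gPAM has $\bN=\mathbf g(U)\Xi$. The generalised KPZ equation has $\bN=\mathbf g_1(U)(\partial U)^2+\mathbf g_2(U)\Xi$, with $\gamma>\frac32$ and $\eta\in(0,\frac12)$. For $\Phi^4_3$, one takes $\bN=-U^3$, $\gamma>1$ and $\eta\in(-\frac23,-\frac12)$, and $Y_0$ lifts the solution to the linear equation.

\subsection{Shifted models}

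Let $\ell_\delta$ be the BPHZ character of $\xi_\delta$, so that $\ell^s_\delta(\tau):=s^{[\tau]}\ell_\delta(\tau)$ is that of $s\xi_\delta$. On $\CT_n$, let $\bar\ell_\delta$ be the character that equals $\ell_\delta$ on trees of colour $0$ only and vanishes on all other trees. For $\omega\in B$ and $h^1,\dots,h^n\in\CH$, set
\[
\mathbf Z_\delta(\omega,h^1,\dots,h^n):=Z\big((\omega_\delta,h^1_\delta,\dots,h^n_\delta),\bar\ell_\delta\big).
\]
Call a sequence $\delta_j\to0$ \emph{fast} if $\E\|Z'_{\delta_j};Z'_0\|^2\le16^{-j}$. Any two null sequences have subsequences that interlace to a fast one. Hence a deterministic quantity that converges along every fast sequence converges as $\delta\to0$.

\begin{lemma}\label{lem:models}
Fix a fast sequence. There is a compact set $\Omega_0=-\Omega_0$ with $\mu(\Omega_0)>\frac12$ such that, for all $n$ and $r$, the models $\mathbf Z_{\delta_j}(\omega,h^1,\dots,h^n)$ are bounded and converge, uniformly over $\omega\in\Omega_0$ and $\|h^i\|\le r$.
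\end{lemma}

\begin{proof}
Let $\tau\in\CT_n$ be a tree whose noise symbols of non-zero colour have colours $i_1,\dots,i_q$, so $q\le N_*$. Recolour them by the \emph{distinct} colours $1,\dots,q$ to get $\tau'\in\CT_{N_*}$. Let $\sigma$ be a substitution (Appendix~\ref{app:tech}) with $\Xi^0\mapsto\Xi^0$ and $\Xi^l\mapsto\Xi^{i_l}$ for $l\le q$, so that $\sigma\tau'=\tau$. By \eqref{eq:natural}, the action of $(\Pi,\Gamma)=\mathbf Z_\delta(\omega,h^1,\dots,h^n)$ on $\tau$ is obtained from the action on $\tau'$ of the model with noises $(\omega_\delta,h_\delta^{i_1},\dots,h^{i_q}_\delta)$ and character $\bar\ell_\delta$.

Each non-zero colour occurs at most once in $\tau'$, and this has two consequences. First, the action on $\tau'$ is affine in each of the last $q$ noises. Second, it does not change if $\bar\ell_\delta$ is replaced by the BPHZ character of $Z'_\delta$, because the two agree on all subtrees of $\tau'$ (Appendix~\ref{app:tech}).

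A continuous affine function $\phi$ on $B$ satisfies $\phi(h)=\E[\phi(\xi)(1+\xi(h))]$. Write $(\Pi',\Gamma')=Z'_\delta$, and let $\E'$ be the expectation over $\xi^1,\dots,\xi^{N_*}$ at fixed $\xi^0=\omega$. We obtain
\[
\Pi_z\tau=\E'[X\,\Pi'_z\tau'],\qquad\Gamma_{z\bar z}\tau=\sigma\,\E'[X\,\Gamma'_{z\bar z}\tau'],\qquad X:=\prod_{l=1}^q\big(1+\xi^l(h^{i_l})\big).
\]
The same formula holds for the stochastic convolution, if that is part of the model. Since $\E'X^2\le(1+r^2)^{N_*}$, the Cauchy--Schwarz inequality gives
\[
\|\mathbf Z_{\delta_j};\mathbf Z_{\delta_{j+1}}\|\le C_{n,r}\,d_j(\omega),\qquad d_j(\omega)^2:=\E'\|Z'_{\delta_j};Z'_{\delta_{j+1}}\|^2\quad(j\ge1).
\]
Likewise $\|\mathbf Z_{\delta_1}\|\le C_{n,r}d_0(\omega)$ with $d_0^2:=\E'\|Z'_{\delta_1}\|^2$. As the sequence is fast, $D:=\sum_j2^jd_j$ is finite almost surely. For large $M$, take $\Omega_0$ to be a compact symmetric subset of $\{D(\omega)+D(-\omega)\le M\}$ of measure greater than $\frac12$.
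\end{proof}

We denote the limit by $\mathbf Z(\omega,h^1,\dots,h^n)$. On the original structure $\CT$, put
\[
Z_\delta(s,\omega,h):=Z(s\omega_\delta+h_\delta,\ell_\delta^s).
\]
These models satisfy both identities in Definition~\ref{def:regular}(a), the second because $\ell_\delta(\tau)=0$ for odd $[\tau]$. They are related to $\mathbf Z_\delta(\omega,h)$ by \eqref{eq:natural} with $\sigma\Xi=s\Xi^0+\Xi^1$. This substitution is polynomial in $s$ and has the left inverse $\Xi^0\mapsto0$, $\Xi^1\mapsto\Xi$. Lemma~\ref{lem:models} therefore has the following consequences.
\begin{itemize}
\item The limit $Z(s,\omega,h)$ along $(\delta_j)$ exists, uniformly for $\omega\in\Omega_0$ and bounded $(s,h)$. By (a) it exists for all $\omega\in\Omega$, and $Z(\eps,\xi,0)$ is almost surely the BPHZ model of $\eps\xi$.
\item The model $\LL(h):=Z(0,\omega,h)$ does not depend on $\omega$, and
\begin{equation}\label{eq:close}
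\|Z(s,\omega,h);\LL(h)\|\le C_r|s|\qquad\text{for }\omega\in\Omega_0,\ |s|\le1,\ \|h\|\le r.
\end{equation}
\item The map $\LL$ is weakly continuous on balls. Indeed, it is the uniform limit of the canonical lifts of $h_\delta$, and mollification is compact.
\end{itemize}
The precise meaning of $w_h$ is $\Phi(\LL(h))$, and non-explosion means $\LL(h)\in\CM_T$.

\subsection{The linearised equation}

We need to invert the linearisation of \eqref{eq:fp} on the whole time interval, with bounds that depend only on the size of the model. Write $\|\cdot\|_t$ for the norm of $\CD$ or $\bar\CD$ over $(0,t]$, with $\|\cdot\|_0=0$.

\begin{lemma}\label{lem:volterra}
Consider a model on $\CT_n$ of norm at most $M$, and a linear map $L:\CD\to\bar\CD$ with $\|LV\|_t\le M\|V\|_t$ for all $t\le T$. Then $\Id-\CP L$ is invertible on $\CD$, and the norm of the inverse is bounded in terms of $M$ and $n$.
\end{lemma}

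\begin{proof}
We claim that there are $\theta,C>0$ such that, for $V\in\bar\CD$ and $0\le t\le t'\le(t+\theta)\wedge T$,
\begin{equation}\label{eq:step}
\|\CP V\|_{t'}\le\frac1{2M}\|V\|_{t'}+C\|V\|_t.
\end{equation}
Let $W$ be $\CP V$ expanded to order $\gamma+\kappa$, and let $b,l>0$ be small. By \eqref{eq:schauder}, points and pairs of points with times at most $2b$ contribute at most $Cb^\kappa\|V\|_{t'}$ to the left side. All other points and pairs in the definition of the norm \cite[Def.~6.2]{Hai} have times at least $b$, where the weights are bounded above and below. For pairs at distance at most $l$ we use the additional regularity $\kappa$ in \eqref{eq:schauder}, and for the others the triangle inequality. Their contribution is then at most
\[
C_b\,l^\kappa\|V\|_{t'}+C_{b,l}\sup\{|W(z)|:z\in[b,t']\times\T^d\}.
\]
For such $z$ and $\theta\le b/2$, the point $\bar z=z-(\theta,0)$ has its time in $[b/2,t]$. Using \eqref{eq:schauder} up to time $t$ and up to time $t'$, we find $\kappa'>0$ with
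\[
|W(z)|\le|\Gamma_{z\bar z}W(\bar z)|+|W(z)-\Gamma_{z\bar z}W(\bar z)|\le C_b\|V\|_t+C_b\,\theta^{\kappa'}\|V\|_{t'}.
\]
Choosing first $b$, then $l$, then $\theta$ proves \eqref{eq:step}.

Now let $V\in\CD$, $\varsigma\in[0,1]$ and $Y=V-\varsigma\CP LV$. By \eqref{eq:step}, $\|V\|_{t'}\le2\|Y\|_T+2CM\|V\|_t$. Finitely many iterations give $\|V\|_T\le C'\|Y\|_T$, uniformly in $\varsigma$. The method of continuity in $\varsigma$ concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
Define $u(s,\omega,h):=\Phi(Z(s,\omega,h))$ if this model lies in $\CM_T$, and $u:=\infty$ otherwise. Property (a) is inherited from the models. Since $\LL$ is weakly continuous and $\CM_T$ is open, there is $r>r_0$ such that $\{\LL(h):\|h\|\le r\}$ is a compact subset of $\CM_T$. This gives (c). By (S2) and \eqref{eq:close}, there is $s_0>0$ such that the fixed point $U(s,\omega,h)$ exists and is uniformly bounded for $\omega\in\Omega_0$, $|s|\le s_0$ and $\|h\|\le r$.

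To prove (b), fix $\omega\in\Omega_0$, $\|h\|<r$ and unit vectors $k^1,\dots,k^n\in\CH$. We work in the single Banach space $\CD$ over the model $\mathbf Z(\omega,h,k^1,\dots,k^n)$, whose norm is bounded independently of these choices. For $|s|<s_0$ and $t\in\R^n$ near $0$, set
\[
\sigma_{s,t}\Xi:=s\Xi^0+\Xi^1+\sum_it_i\Xi^{i+1},\qquad\hat U(s,t):=\sigma_{s,t}\,U\Big(s,\omega,h+\sum_it_ik^i\Big).
\]
By Appendix~\ref{app:tech}, $\hat U(s,t)$ is uniformly bounded in $\CD$ and solves
\begin{equation}\label{eq:fpext}
\hat U=\CP\bN_{s,t}(\hat U)+Y_0(s,t).
\end{equation}
This is \eqref{eq:fp} with each $Y_i$ replaced by $Y_i(s,t):=\sigma_{s,t}Y_i$. The $Y_i$ are built by multilinear operations, so the $Y_i(s,t)$ are polynomials in $(s,t)$. They are uniformly bounded for $|s|,|t|\le1$, and hence so are their coefficients. Together with \eqref{eq:taylor}, this shows that $(s,t,\hat U)\mapsto\bN_{s,t}(\hat U)$ is smooth, with derivatives uniformly bounded on bounded sets.

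The estimates for products and compositions are local in time. Lemma~\ref{lem:volterra} therefore applies to $L=D\bN_{s,t}(\hat U)$, and to averages of such operators along a segment. The latter shows that \eqref{eq:fpext} has at most one solution. By the implicit function theorem, $\hat U(s,t)$ is smooth. Differentiating \eqref{eq:fpext} expresses each derivative of $\hat U$ as $(\Id-\CP L)^{-1}$ applied to a bounded expression in lower derivatives. By induction all derivatives are uniformly bounded, and by (S2) the same is true of
\[
u\Big(s,\omega,h+\sum_it_ik^i\Big)=\CR\CP\bN_{s,t}(\hat U(s,t))+\CR\sigma_{s,t}Y.
\]
Thus $u(\cdot,\omega,\cdot)$ is smooth on finite-dimensional affine subspaces, and its directional derivatives of each order are uniformly bounded multilinear maps. Taylor's formula along segments upgrades this to Fr\'echet smoothness, which is (b).

If the $g_i$ are analytic, then $\bN_{s,t}$ extends holomorphically, with uniform bounds, to a complex ball of uniform radius around $\hat U(s_*,0)$, for any $|s_*|<s_0$; see Appendix~\ref{app:tech}. For $V=\hat U-\hat U(s_*,0)$, equation \eqref{eq:fpext} reads $V=(\Id-\CP L)^{-1}\Psi(s,t,V)$, where $\Psi$ is holomorphic and $\|\Psi\|\le C(|s-s_*|+|t|+\|V\|^2)$. This is a contraction on a small ball, for $(s,t)$ in a complex polydisc of uniform radius. Cauchy's estimates with $n=1$ and polarisation give $C_j\le C^{j+1}j!$.
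\end{proof}

\begin{remark}\label{rem:uniform}
The proof applies equally to $u_\delta:=\Phi(Z_\delta(\cdot))$ for $\delta=\delta_j$ and large $j$, with constants independent of $j$. By (S2), $u_{\delta_j}\to u$ on the domain in (b).
\end{remark}

\section{The Hessian and its renormalised trace}\label{sec:hessian}

For $\omega\in\Omega$, let
\[
\rho(\omega):=\min\{\|k\|:k\in\CH,\ \omega-k\in\Omega_0\}.
\]
The minimum is attained and $\rho$ is Borel, since $\Omega_0$ and the closed balls of $\CH$ are compact in $B$. By \eqref{eq:borell}, $\mu(\rho>t)\le e^{-t^2/2}$.

The next lemma generalises the chaos decomposition found in \cite{Klo} for gPAM. As there, the kernels are identified by a Cameron--Martin shift.

\begin{lemma}\label{lem:chaos}
Let $G$ be a scalar function that satisfies \textup{(a)}, and satisfies \textup{(b)} with the ball replaced by a neighbourhood of $h$. Assume that $G_0=G(0,\omega,\cdot)$ does not depend on $\omega$. For $j\ge1$, set $G_j(\omega):=\partial_s^jG(0,\omega,h)$. Then $|G_j|\le C_j(1+\rho)^j$, the operator $A=D^2G_0(h)$ is Hilbert--Schmidt, and almost surely
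\[
G_1(\xi)=\xi(\nabla G_0(h)),\qquad G_2(\xi)=\E[G_2]+I_2(A).
\]
\end{lemma}

\begin{proof}
By (a), for $\omega\in\Omega$ and $k\in\CH$,
\begin{equation}\label{eq:shift}
G_j(\omega+k)=(\partial_s+D_k)^jG(0,\omega,h).
\end{equation}
Taking $\omega\in\Omega_0$ gives the bound, so $G_j\in L^2(\mu)$. In the same way, $\partial_sD_kG(0,\cdot,h)\in L^2(\mu)$. Both this function and $G_1$ are odd by (a), hence centred. Taking expectations in \eqref{eq:shift} gives
\[
\E[G_1(\xi+k)]=\langle\nabla G_0(h),k\rangle,\qquad\E[G_2(\xi+k)]=\E[G_2]+A[k,k].
\]
Comparison with \eqref{eq:stransform} identifies all chaos kernels of $G_1$ and $G_2$. In particular, $A$ is such a kernel and thus Hilbert--Schmidt.
\end{proof}

\begin{proposition}\label{prop:trace}
Let $u$ be the family from Theorem~\ref{thm:regular}, let $\|h\|<r$, and let $F$ be smooth with bounded derivatives near $w_h$. Then $A_\delta$ is trace class for small $\delta$ and converges to $A$ in Hilbert--Schmidt norm. The limit \eqref{eq:Lambda} exists and equals $\E[G_2]$ for $G=F\circ u$.
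\end{proposition}

\begin{proof}
Let $G^\delta=F\circ u_\delta$, with $\delta$ in a fast sequence. By Remark~\ref{rem:uniform}, for each $\omega\in\Omega$ the functions $G^\delta(\cdot,\omega,h)$ converge to $G(\cdot,\omega,h)$ near $s=0$ and have uniformly bounded third derivatives. Hence $G_2^\delta\to G_2$ pointwise. Since $|G^\delta_2|\le C(1+\rho)^2$, the convergence also holds in $L^2(\mu)$. By Lemma~\ref{lem:chaos}, $A_\delta\to A$ in Hilbert--Schmidt norm and $\E[G_2^\delta]\to\E[G_2]$.

Now fix $\delta$, and decouple the noise from the counterterm by setting
\[
\tilde G(s,s',\omega):=F\big(\Phi(Z(s\omega_\delta+h_\delta,\ell_\delta^{s'}))\big).
\]
The proof of Theorem~\ref{thm:regular}, run with noise $0$ in colour $0$ and with directions $k^i$ in the unit ball of $B$, shows that this is a smooth function of $(s',s\omega)\in\R\times B$ near the origin. It is even in $s'$. Therefore
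\[
G_2^\delta(\omega)=q_\delta(\omega)+2\,DF(w_{\delta,h})z_\delta,
\]
where $q_\delta$ is a bounded quadratic form on $B$ that extends $A_\delta$. By Goodman's theorem, $A_\delta$ is trace class and $\E[q_\delta(\xi)]=\Tr A_\delta$. The fast sequence was arbitrary, so the claim follows.
\end{proof}

\section{Reduction to finitely many modes}\label{sec:reduction}

In this section $u$ is an arbitrary regular family, $\hat u^\eps=u(\eps,\xi,0)$, and $\Lambda_F$ and $\Lambda_f$ stand for $\E[G_2]$. We treat two cases in parallel.
\begin{itemize}
\item In the \emph{Laplace case}, $G=F\circ u$ and $\frac12r_0^2=m-\inf F$.
\item In the \emph{tail case}, $G=f\circ u$ and $\frac12r_0^2=m$.
\end{itemize}
In both, we assume that the radius satisfies $r>r_0$, as Theorem~\ref{thm:regular} guarantees, and we fix $r_1\in(r_0,r)$.

Call $(h_j)$ \emph{minimising} if $\FF(h_j)\to m$ in the Laplace case, and if $\limsup\|h_j\|\le r_0$ and $\liminf G_0(h_j)\ge a$ in the tail case. By (c), any weak limit point of such a sequence belongs to $K$, and the norms must then converge as well. Hence $K$ is non-empty and compact, and
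\begin{equation}\label{eq:compact}
\dist(h_j,K)\to0\quad\text{for every minimising sequence.}
\end{equation}

\subsection{Localisation}

Let $E\subset\CH$ be finite-dimensional, with orthogonal projections $P$ onto $E$ and $P^\perp$ onto $E^\perp$. Extend $P$ to a measurable linear map on a subspace of $B$ of full measure. Then $P\xi$ is a standard Gaussian vector in $E$. It is independent of $\xi^\perp:=\xi-P\xi$, whose Cameron--Martin space is $E^\perp$.

By Lusin's theorem, $P$ is continuous on a compact symmetric set $\Omega_0'\subset\Omega_0$ of measure greater than $\frac12$. Let $\Omega_\perp:=(\Id-P)\Omega_0'$, and let $\rho_\perp$ be the distance to $\Omega_\perp$ along $E^\perp$. We have $u(s,\omega-P\omega,h)=u(s,\omega,h-sP\omega)$, and $P$ is bounded on $\Omega_0'$. Hence (b) holds on $\Omega_\perp$ for any radius less than $r$, with $s_0$ and the constants now depending on $E$. Bounds on derivatives in $h$ alone do not depend on $E$.

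By \eqref{eq:borell}, $\P(\rho_\perp(\xi^\perp)>t)\le e^{-t^2/2}$. By independence, $Q^2:=\|P\xi\|^2+\rho_\perp(\xi^\perp)^2$ satisfies $\E[e^{pQ^2/2}]<\infty$ for all $p<1$. Consequently, for every $r'>0$,
\begin{equation}\label{eq:Q}
\P(\eps Q>r')\le e^{-(r'^2/2-o(1))/\eps^2},\qquad\E\big[e^{Q^2/2};\,\eps Q\le r'\big]\le e^{o(1)/\eps^2}.
\end{equation}

\begin{lemma}\label{lem:local}
Let $\beta>0$, and assume $\|P^\perp h\|\le\beta/2$ for all $h\in K$. Then, for some $c>0$, the complement of
\[
\mathcal E:=\{\dist(\eps P\xi,K)\le2\beta,\ \ \eps\rho_\perp(\xi^\perp)\le\beta\}
\]
contributes $O(e^{-(m+c)/\eps^2})$ to $J(\eps)$, respectively to $p(\eps)$.
\end{lemma}

\begin{proof}
Write $\xi^\perp=\omega+k$ with $\omega\in\Omega_\perp$, $k\in E^\perp$ and $\|k\|=\rho_\perp(\xi^\perp)$. With $h':=\eps P\xi+\eps k$, we have $\hat u^\eps=u(\eps,\omega,h')$ and $\|h'\|=\eps Q$. If $\dist(h',K)\le\beta/2$, then $\eps\|k\|=\|P^\perp h'\|\le\beta$ and $\mathcal E$ occurs. So $\dist(h',K)>\beta/2$ off $\mathcal E$. Moreover, $\|\hat u^\eps-w_{h'}\|_\CX\le C\eps$ whenever $\eps Q\le r_1$.

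In the tail case, \eqref{eq:compact} now gives $r'>r_0$ such that, for small $\eps$, the event $\{f(\hat u^\eps)\ge a\}\setminus\mathcal E$ is contained in $\{\eps Q>r'\}$. The claim follows from \eqref{eq:Q}.

In the Laplace case, $\{\eps Q>r_1\}$ contributes at most $\exp(-(\inf F+r_1^2/2-o(1))/\eps^2)$, and $\inf F+r_1^2/2>m$. On $\{\eps Q\le r_1\}\setminus\mathcal E$, \eqref{eq:compact} gives $\FF(h')\ge m+2c$ for some $c>0$. Since $F$ is continuous and $\{w_h:\|h\|\le r_1\}$ is compact, we have, uniformly on this event,
\[
F(\hat u^\eps)\ge F(w_{h'})-o(1)\ge m+2c-o(1)-\tfrac12\eps^2Q^2.
\]
Now apply the second bound in \eqref{eq:Q}.
\end{proof}

\subsection{Integrating out the remaining modes}

Fix an even $\chi\in C_c^\infty((-3,3);[0,1])$ with $\chi=1$ on $[-2,2]$. Consider scalar functions $\Theta(s,\omega,x,y)$ and $\phi(s,\omega,x,y)$ of $y\in E^\perp$ and of a parameter $x$ in a finite-dimensional manifold $O$. We assume the following.
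\begin{itemize}
\item Both satisfy (a) in the variables $(s,\omega,y)$, for shifts $k\in E^\perp$.
\item For $\omega\in\Omega_\perp$, small $|s|$, $x\in O$ and $\|y\|<4\beta$, both are smooth in $(s,x,y)$ with uniformly bounded derivatives. Their values $\Theta_0$ and $\phi_0$ at $s=0$ do not depend on $\omega$.
\item On this domain,
\begin{equation}\label{eq:small}
\|\nabla_y\Theta_0(x,0)\|\le\beta/2,\qquad\|D_y^2\Theta\|_{\mathrm{op}}\le\tfrac14.
\end{equation}
\end{itemize}
Then $y\mapsto-\nabla_y\Theta_0(x,y)$ is a contraction of the closed ball of radius $\beta$. Its fixed point $y(x)$ is the unique minimiser of the strictly convex function $\Theta_0(x,y)+\frac12\|y\|^2$ on $\{\|y\|<4\beta\}$. We call the minimal value $I(x)$. By the implicit function theorem, $y$ and $I$ are smooth, and analytic if $\Theta_0$ is.

\begin{proposition}\label{prop:fibre}
There is a function $\tilde\alpha$, smooth on $O\times(-\eps_0,\eps_0)$ and even in $\eps$, such that for $0<\eps<\eps_0$
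\[
\E\Big[\chi\Big(\frac\eps\beta\,\rho_\perp\Big(\xi^\perp-\frac{y(x)}\eps\Big)\Big)\,\big(\phi\,e^{-\Theta/\eps^2}\big)(\eps,\xi^\perp,x,0)\Big]=\tilde\alpha(x,\eps)\,e^{-I(x)/\eps^2}.
\]
With all functions evaluated at $(x,y(x))$,
\begin{equation}\label{eq:alpha0}
\tilde\alpha(x,0)=\phi_0\,\exp\big(-\tfrac12\E[\partial_s^2\Theta(0,\xi^\perp)]\big)\,\dett(\Id+D_y^2\Theta_0)^{-1/2}.
\end{equation}
\end{proposition}

\begin{proof}
Write $y=y(x)$ and $\rho_\perp=\rho_\perp(\xi^\perp)$. Shift $\xi^\perp$ by $y/\eps$. By the Cameron--Martin theorem and (a), the expectation equals
\[
\E\Big[\chi(\eps\rho_\perp/\beta)\,\phi(\eps,\xi^\perp,x,y)\exp\Big(-\frac{\Theta(\eps,\xi^\perp,x,y)+\eps\,\xi^\perp(y)+\frac12\|y\|^2}{\eps^2}\Big)\Big].
\]
Lemma~\ref{lem:chaos}, applied to the law of $\xi^\perp$, gives $\partial_s\Theta(0,\xi^\perp,x,y)=\xi^\perp(\nabla_y\Theta_0)=-\xi^\perp(y)$ almost surely. The term of first order in $\eps$ thus cancels, and the asserted identity holds with
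\[
\tilde\alpha(x,\eps):=\E\big[\chi(\eps\rho_\perp/\beta)\,\phi(\eps,\xi^\perp,x,y)\,e^{-R}\big],\qquad R:=\int_0^1(1-t)\,\partial_s^2\Theta(t\eps,\xi^\perp,x,y)\,dt.
\]
This formula also makes sense for $\eps\le0$.

Write $\xi^\perp=\omega+k$ with $\omega\in\Omega_\perp$ and $\|k\|=\rho_\perp$. On the support of the cut-off and for $|s|\le|\eps|$, we have $\|y+sk\|<4\beta$ and
\[
\partial_s^j\Theta(s,\xi^\perp,x,y)=(\partial_s+D_k)^j\Theta(s,\omega,x,y+sk),
\]
and likewise for $\phi$. By \eqref{eq:small}, $|R|\le C(1+\rho_\perp)+\frac18\rho_\perp^2$. Every derivative in $(x,\eps)$ of $R$, of $\phi$ and of the cut-off is bounded by a polynomial in $\rho_\perp$. Hence every derivative of the integrand is bounded by a multiple of the integrable function $e^{\rho_\perp^2/4}$, and $\tilde\alpha$ is smooth.

Evenness follows from (a) and the symmetry $\xi^\perp\mapsto-\xi^\perp$, which preserves $\rho_\perp$. Finally, \eqref{eq:alpha0} follows from Lemma~\ref{lem:chaos} and \eqref{eq:det2}.
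\end{proof}

\paragraph*{--- The choice of $E$.}
Below we first choose $\beta$ small, then $\theta\in(0,\beta^2)$, and then $E$ of dimension at least two such that
\[
\|P^\perp h\|+\|P^\perp\nabla G_0(h)\|+\|P^\perp D^2G_0(h)\|_{\mathrm{op}}\le\theta\qquad\text{for all }h\in K.
\]
This is possible because $K$ is compact and $D^2G_0(h)$ is a compact operator, by Lemma~\ref{lem:chaos}, that depends continuously on $h$. If $K=\{\sh\}$, we also require $\sh\in E$. Let $\omega\in\Omega_\perp$ and $\dist(h',K)\le11\beta$. Expanding around a nearest point of $K$ gives
\begin{equation}\label{eq:flat}
\begin{aligned}
\|P^\perp\nabla G(s,\omega,h')\|&\le C\beta^2+C_E|s|,\\
\|P^\perp D^2G(s,\omega,h')\|_{\mathrm{op}}&\le C\beta+C_E|s|,
\end{aligned}
\end{equation}
where $C$ depends on neither $\beta$ nor $E$. Also, \eqref{eq:shift} with $\omega=\xi^\perp$ and $k=P\xi$ gives, by independence,
\begin{equation}\label{eq:meanperp}
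\E[G_2(\xi^\perp)]=\E[G_2(\xi)]-\Tr_EA.
\end{equation}

\subsection{Laplace functionals}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Let $n=\dim E$ and $O=\{x\in E:\dist(x,K)<3\beta\}$. Take
\[
\Theta(s,\omega,x,y)=G(s,\omega,x+y)+\tfrac12\|x\|^2,\qquad\phi=1.
\]
For small $\beta$ and then small $s$, (H3) provides the required smoothness, and \eqref{eq:flat} implies \eqref{eq:small}. We have $I(x)=\FF(x+y(x))\ge m$. For $h\in K$, uniqueness of the minimiser in $y$ gives $y(Ph)=P^\perp h$. Hence $\{I=m\}=PK$.

Since $\hat u^\eps=u(\eps,\xi^\perp,\eps P\xi)$, conditioning on $x=\eps P\xi$ gives
\[
J(\eps)=(2\pi\eps^2)^{-n/2}\int_E\E\big[e^{-\Theta(\eps,\xi^\perp,x,0)/\eps^2}\big]\,dx,
\]
with $\Theta=\infty$ in case of explosion. Take $\psi\in C_c^\infty(O;[0,1])$ with $\psi=1$ where $\dist(x,K)\le2\beta$. The product of $\psi$ with the cut-off in Proposition~\ref{prop:fibre} equals $1$ on $\mathcal E$, because $\|y(x)\|\le\beta$. By Lemma~\ref{lem:local}, inserting this product costs $O(e^{-(m+c)/\eps^2})$. This proves \eqref{eq:reduction} with $\alpha=(2\pi)^{-n/2}\psi\tilde\alpha$. Positivity on $\{I=m\}$ follows from \eqref{eq:alpha0}.

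If the data are analytic, so is $I$. Expand $\alpha$ in powers of $\eps^2$ and apply \eqref{eq:agv} to each coefficient. This gives an expansion of the form \eqref{eq:general}. Integrating over a ball of radius $\eps$ around a minimiser of $I$ shows that $e^{m/\eps^2}J(\eps)$ is bounded away from zero. The expansion is therefore non-trivial, and $\nu\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nondeg}]
Now $I$ has the unique minimiser $\sh\in E$, and $y(\sh)=0$. The Hessian $S$ of $I$ at $\sh$ is the Schur complement of the $E^\perp$-block $\Id+A_\perp$ in $\Id+A$, so it is positive definite. As $\alpha$ is even in $\eps$, the classical Laplace method gives an expansion in powers of $\eps^2$. By \eqref{eq:alpha0} and \eqref{eq:meanperp},
\[
a_0=(\det S)^{-1/2}\,\dett(\Id+A_\perp)^{-1/2}\,e^{-\frac12(\Lambda_F(\sh)-\Tr_EA)}.
\]
By \eqref{eq:schur}, this is the first expression in \eqref{eq:a0}. The second follows from Proposition~\ref{prop:trace} and the continuity of $\dett$.

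Assume now that the data are analytic, and let $\beta$ be small. Apply Lemma~\ref{lem:local} with $E=\R\sh$ and with $\beta/4$ in place of $\beta$. On $\mathcal E$ we have $\eps\rho(\xi-\sh/\eps)\le\frac34\beta+C\eps\le\beta$. Since $\nabla G_0(\sh)=-\sh$, Lemma~\ref{lem:chaos} and a shift by $\sh/\eps$ give
\[
e^{m/\eps^2}J(\eps)=\E\big[e^{-R(\eps)};\,\eps\rho\le\beta\big]+O(e^{-c/\eps^2}),\qquad R(s):=\sum_{j\ge2}\frac{G_j}{j!}s^{j-2}.
\]
Here $|G_j|/j!\le C^j(1+\rho)^j$. On the complex disc $|s|\le4\beta/(1+\rho)$, it follows that
\[
|e^{-R(s)}|\le X:=\exp\big(-\tfrac12G_2+C\beta(1+\rho)^2\big).
\]
Since $\Id+p'A>0$ for some $p'>1$, \eqref{eq:det2} and H\"older's inequality show that $X\in L^p$ for some $p>1$, provided $\beta$ is small.

Let $X_j$ be the Taylor coefficients of $e^{-R}$ at $0$. Cauchy's estimate gives $|X_j|\le X\big((1+\rho)/(4\beta)\big)^j$. For $\eps\le\beta$ and all $N$, we deduce
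\[
\Big|e^{-R(\eps)}\mathbf 1_{\eps\rho\le\beta}-\sum_{j<N}X_j\eps^j\Big|\le2X\Big(\frac{\eps(1+\rho)}\beta\Big)^N.
\]
Indeed, if $\eps\rho\le\beta$, then $\eps$ is at most half the radius of the disc, and we sum the tail of the series. Otherwise $\eps(1+\rho)/\beta>1$, and we bound the finite sum directly.

The Gaussian tail of $\rho$ gives $\E[X(1+\rho)^N]\le C^{N+1}N^{N/2}$. By symmetry, $\E[X_j]=0$ for odd $j$. Thus $a_j=\E[X_{2j}]$ satisfies $|a_j|\le C^{j+1}j!$, and truncation before order $\eps^N$ leaves an error of at most $C(CN\eps^2)^{N/2}+O(e^{-c/\eps^2})$. Taking $N$ to be a small multiple of $\eps^{-2}$ proves \eqref{eq:gevrey}.
\end{proof}

\subsection{Tail probabilities}

The idea is to solve for the radial part of $P\xi$ at which the level $a$ is reached. This turns the probability into a Laplace functional.

\begin{proof}[Proof of Theorem~\ref{thm:tails}]
(i) The function $M(t):=\max_{\|v\|\le1}G_0(tv)$ is Lipschitz on $[0,r)$. Consider a level $a$ with $r_0<r$, so that $M(r_0)=a$. If $\nabla G_0(h)=0$ for some $h\in K$, then
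\[
M(t)\ge G_0(th/r_0)\ge a-C(t-r_0)^2.
\]
So $M'(r_0)$ vanishes or does not exist. A Lipschitz function maps the set of such points to a null set. Countably many radii $r$ cover all admissible levels.

(ii) Each $h\in K$ maximises $G_0$ on the ball of radius $r_0$. Hence $\nabla G_0(h)=h/\lambda$, where $\lambda$ stays in a compact subset of $(0,\infty)$. Let $\dim E=n+1$, and use polar coordinates $x=tv$ on $E$. Set
\[
O:=\{v\in E:\|v\|=1,\ \dist(r_0v,K)<5\beta\}.
\]
Let $v\in O$, and pick $h\in K$ with $\|r_0v-h\|<5\beta$. Let $\omega\in\Omega_\perp$, $y\in E^\perp$ with $\|y\|<4\beta$, and $|t-r_0|\le2\beta$. For small $\beta$ and then small $s$,
\[
\partial_tG(s,\omega,tv+y)\ge r_0/\lambda-C\beta-C_E|s|\ge c_0>0,
\]
with $c_0$ independent of $\beta$ and $E$. Since $\langle h,r_0v-h\rangle=-\frac12\|r_0v-h\|^2$ and $|\langle h,y\rangle|\le4\beta\theta$, we also have
\[
|G(s,\omega,r_0v+y)-a|\le C\beta^2+C_E|s|.
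\]
The equation $G(s,\omega,tv+y)=a$ therefore has a unique root $\mathfrak t(s,\omega,v,y)$ with $|\mathfrak t-r_0|\le2\beta$, and in fact $|\mathfrak t-r_0|\le\beta$. The root is smooth with bounded derivatives, and it inherits (a) by uniqueness. Put
\[
\Theta:=\tfrac12\mathfrak t^2,\qquad\phi:=\int_0^\infty(\mathfrak t^2+2s^2\varsigma)^{(n-1)/2}e^{-\varsigma}\,d\varsigma.
\]
Implicit differentiation gives
\[
D_y\mathfrak t=-\frac{D_yG}{\partial_tG},\qquad
D_y^2\mathfrak t=-\frac{D_y^2G+2\,\partial_tD_yG\,D_y\mathfrak t+\partial_t^2G\,(D_y\mathfrak t)^2}{\partial_tG}
\]
as linear and quadratic forms. So \eqref{eq:flat} implies \eqref{eq:small} for small $\beta$ and $s$.

Write $\mathfrak t_0$ for $\mathfrak t$ at $s=0$. The map $(v,y)\mapsto\mathfrak t_0(v,y)v+y$ parametrises the hypersurface $\{G_0=a\}$ near $K$. In these coordinates, $\frac12\|h\|^2$ equals $\Theta_0+\frac12\|y\|^2$. Hence $I\ge m$, with equality exactly at the points $Ph/\|Ph\|$, $h\in K$.

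On $\mathcal E$, the polar coordinates of $\eps P\xi$ satisfy $|t-r_0|\le2\beta$ and $\dist(r_0v,K)\le4\beta$. Take $\psi\in C_c^\infty(O;[0,1])$ equal to $1$ for such $v$. By Lemma~\ref{lem:local}, we may insert into $p(\eps)$ the factor $\psi(v)\mathbf 1_{|t-r_0|\le2\beta}$ and the cut-off from Proposition~\ref{prop:fibre}, which does not depend on $t$. On their support, the event $f(\hat u^\eps)\ge a$ reads $t\ge\mathfrak t(\eps,\xi^\perp,v,0)$. Dropping the constraint $t\le r_0+2\beta$ costs at most $\P(\eps\|P\xi\|>r_0+2\beta)=O(e^{-(m+c)/\eps^2})$. Since
\[
\int_{\mathfrak t}^\infty t^ne^{-t^2/(2\eps^2)}\,dt=\eps^2\,\phi\,e^{-\Theta/\eps^2}\qquad\text{at }s=\eps,
\]
Proposition~\ref{prop:fibre} yields
\begin{equation}\label{eq:tailred}
p(\eps)=\frac{\eps^{1-n}}{(2\pi)^{(n+1)/2}}\int_O\psi(v)\,\tilde\alpha(v,\eps)\,e^{-I(v)/\eps^2}\,dv+O\big(e^{-(m+c)/\eps^2}\big).
\end{equation}
This is \eqref{eq:reduction} for $\eps^{-1}p(\eps)$. For analytic data, $\mathfrak t_0$ and $I$ are analytic, and \eqref{eq:general} follows as before.

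(iii) Here $\sh\in E$ corresponds to $(v,y)=(e,0)$. The tangent space of $\{G_0=a\}$ at $\sh$ is $e^\perp$. So $D\mathfrak t_0=0$ at $(e,0)$, and the parametrisation has differential $(v',y')\mapsto r_0v'+y'$. The function $\frac12\|h\|^2-\lambda G_0(h)$ is critical at $\sh$, so the Hessian of $\frac12\|h\|^2$ along the hypersurface is $\Id-\lambda A'$. Consequently $D_y^2\Theta_0=-\lambda A_\perp$, and $I$ has Hessian $r_0^2S$ at $e$, where $S$ is the Schur complement of the $E^\perp$-block in $\Id-\lambda A'$.

Since $\nabla G_0(\sh)\in E$, we have $G_1(\xi^\perp)=0$ and thus $\partial_s\mathfrak t=0$ at $s=0$, almost surely. Therefore
\[
\partial_s^2\Theta=-r_0\,G_2(\xi^\perp)/\partial_tG=-\lambda\,G_2(\xi^\perp).
\]
Finally, $\phi_0=r_0^{n-1}$. The classical Laplace method in \eqref{eq:tailred}, together with \eqref{eq:alpha0} and \eqref{eq:meanperp}, gives the expansion with
\[
b_0=\frac{\exp\big(\frac\lambda2(\Lambda_f(\sh)-\Tr_EA)\big)}{\sqrt{2\pi}\,r_0\,(\det S)^{1/2}\dett(\Id-\lambda A_\perp)^{1/2}}.
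\]
Apply \eqref{eq:schur} to $-\lambda A'$, and use $\Tr_EA=A[e,e]+\Tr_{E\cap e^\perp}A$, to obtain \eqref{eq:b0}.
\end{proof}

\section{Two examples}\label{sec:examples}

\subsection{The dynamical $\Phi^4_3$ model}

\begin{proof}[Proof of Corollary~\ref{cor:examples}\,\textup{(i)}]
Here $\CH=L^2$, and explosion means blow-up of the $\mathcal C^\eta$-norm, with $\eta<-\frac12$. Testing the equation for $w_{\delta,h}$ with its time derivative bounds $w_{\delta,h}$ in $L^\infty([0,T];H^1)$, uniformly in $\delta$. Hence $w_h$ never explodes. By monotonicity of the cube, it is the unique solution to $(\partial_t-\Delta)w+w^3=h$ in that space.

Choose a smooth $v$ with $v(0)=0$ and $\langle v(T),\varphi\rangle=1$. For $\varsigma\in\R$, the function $w_h+\varsigma v$ is the solution driven by
\[
h^\varsigma:=h+\mathbf 1_{[0,T]}\big(\varsigma(\partial_t-\Delta)v+(w_h+\varsigma v)^3-w_h^3\big).
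\]
Since $H^1\subset L^6$, this is a polynomial curve in $\CH$. For $f(u)=\langle u(T),\varphi\rangle$, we get $f(w_{h^\varsigma})=f(w_h)+\varsigma$. So every level is attained, and the gradient of $f(w_\bullet)$ vanishes nowhere. The data are analytic, and Theorem~\ref{thm:tails}(ii) applies.
\end{proof}

\subsection{The KPZ equation on the line}

Here the regular family comes from the chaos expansion.

\begin{lemma}\label{lem:series}
Let $f_{n,i}$ be symmetric elements of $\CH^{\otimes n}$ with $\sum_{n,i\ge0}R^{n+i}\sqrt{n!}\,\|f_{n,i}\|<\infty$ for all $R$. For every $r$, there is an analytic regular family $u$ of radius $r$ such that, for $\eps\le1$,
\[
u(\eps,\xi,0)=\sum_{n,i}\eps^{n+2i}I_n(f_{n,i})\quad\text{a.s.},\qquad w_h=\sum_n\langle f_{n,0},h^{\otimes n}\rangle.
\]
\end{lemma}

\begin{proof}
Let $P_N$ project onto the first $N$ vectors of an orthonormal basis of $\CH$ taken from $B^*$. With $\xi'$ a copy of $\xi$ and a bilinear pairing, set
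\[
u_N(s,\omega,h):=\sum_{n,i\le N}s^{2i}\,\E'\big\langle f_{n,i},\big(P_N(s\omega+h+\sqrt{-1}\,s\xi')\big)^{\otimes n}\big\rangle.
\]
These polynomials satisfy (a) and (c). The average over $\xi'$ produces Wick powers, so
\[
u_N=\sum_{n,i\le N}\sum_{j\le n}s^{j+2i}\big\langle X^N_{n,i,j}(\omega),h^{\otimes(n-j)}\big\rangle,\qquad X^N_{n,i,j}:=\binom nj I_j(P_N^{\otimes n}f_{n,i}),
\]
where $I_j$ acts on $j$ of the $n$ variables. The $X^N_{n,i,j}$ converge in $L^2(\mu;\CH^{\otimes(n-j)})$ as $N\to\infty$, and their norms are at most $2^n\sqrt{n!}\,\|f_{n,i}\|$. By dominated convergence, $(u_N)$ is Cauchy in $L^1(\mu)$ for the supremum norm over complex $|s|\le2$ and $\|h\|\le2r$.

As in Lemma~\ref{lem:models}, a subsequence is bounded and converges uniformly on a suitable set $\Omega_0$. Let $u$ be its limit where that exists, and $\infty$ elsewhere. Then (a) and (c) pass to the limit, and Cauchy's estimates give (b) and analyticity.
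\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}\,\textup{(ii)}]
Let $\mathcal Z_\eps(x)$ be the fundamental solution from $(0,x)$ to $(1,0)$ for the noise $\eps\xi$, and let $p_1$ be the standard Gaussian density. By scaling, $e^{\mathfrak h_t}$ has, in the three cases, the law of
\[
\int_\R\mathcal Z_\eps(x)\,dx,\qquad\frac{\mathcal Z_\eps(0)}{p_1(0)},\qquad\int_\R e^{\eps^2|x|/2}\,\big(e^{\eps W(x)-\eps^2|x|/2}\mathcal Z_\eps(x)\big)\,dx,
\]
with $\eps=t^{1/4}$. In the third case we include $W'$ in the noise. The $n$-th chaos of $\mathcal Z_\eps(x)$, and that of the bracket, is proportional to $\eps^n$. At $\eps=R$, their second moments are at most $C_Rp_1(x)^2$ and $C_Re^{R^2|x|}p_1(x)^2$, respectively, for every $R$ \cite{BC}. Expand $e^{\eps^2|x|/2}$ in its power series. Since $p_1$ integrates every exponential, the hypothesis of Lemma~\ref{lem:series} holds in all three cases.

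For bounded, compactly supported $h=(h_1,h_2)$, the Feynman--Kac formula gives
\[
w_h=\mathbf E\exp\Big(\int_0^1h_1(1-t,\mathsf B_t)\,dt+\int_0^{\mathsf B_1}h_2(x)\,dx\Big).
\]
Here $\mathsf B$ is a Brownian motion, or a bridge in the second case, and $h_2$ is present only in the third case. By density, $w$ is convex on $\CH$. Taking $h_1$ constant on a large rectangle and $h_2=0$ shows that $w$ attains every positive value. The gradient of a convex function vanishes only at global minima, so $\nabla w\ne0$ wherever $w>0$.

For $a>0$, apply Theorem~\ref{thm:tails}(ii), as proved for regular families, with $f(u)=u$ and level $e^a$. For $a<0$, take $f(u)=-u$ and level $-e^a$. The set $\{w\le e^a\}$ is convex, so the minimiser is unique. Moreover $A=-D^2w\le0$, so $\Id-\lambda A'\ge\Id$ and Theorem~\ref{thm:tails}(iii) applies.
\end{proof}

\appendix

\section{Technical constructions}\label{app:tech}

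\paragraph*{Substitutions.}
Given a matrix $(\sigma_{ij})$, replace every $\Xi^i$ in a tree by $\sum_j\sigma_{ij}\Xi^j$ and expand. This defines a degree-preserving linear map $\sigma:\CT_n\to\CT_{n'}$. Products, derivatives, integration and the two coproducts of \cite{BHZ} redistribute noise symbols without duplicating them and without regard to colour, so they commute with $\sigma$. See \cite[Sec.~5]{CCHS} for a systematic account. The canonical lift of a tree is multilinear in its noises. Therefore the models $(\Pi',\Gamma')=Z(\zeta,\ell)$ and $(\Pi,\Gamma)=Z(\sigma\zeta,\ell\circ\sigma)$, where $(\sigma\zeta)^i=\sum_j\sigma_{ij}\zeta^j$, satisfy
\begin{equation}\label{eq:natural}
\Pi_z=\Pi'_z\sigma,\qquad\sigma\Gamma_{z\bar z}=\Gamma'_{z\bar z}\sigma.
\end{equation}

These identities pass to limits of models. The second shows that $\sigma$ is bounded between the corresponding spaces $\CD^{\gamma,\eta}$. The first gives $\CR'\sigma=\CR$, by uniqueness of the reconstruction. Then $\CP'\sigma=\sigma\CP$, since the polynomial part of $\CP$ is defined through $\Pi$ and $\CR$. Finally, $\sigma$ is multiplicative and fixes polynomials, so it commutes with composition by smooth functions.

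\paragraph*{The BPHZ character.}
By \cite[Sec.~6.3]{BHZ}, the BPHZ character of a tree is a linear combination of products of expectations of canonical lifts. In each product, the factors partition the noise symbols of the tree. For independent centred Gaussian noises, the character thus vanishes whenever some colour occurs an odd number of times. On trees of colour $0$ only, it equals $\ell_\delta$. It therefore agrees with $\bar\ell_\delta$ on every tree in which each non-zero colour occurs at most once.

\paragraph*{Composition.}
On a function-like sector, $\mathbf g(U)(z)$ is given by a finite Taylor series in a truncated algebra. Hence, pointwise,
\begin{equation}\label{eq:taylor}
\mathbf g(U+V)=\sum_{j\le N}\frac{\mathbf g^{(j)}(U)V^j}{j!}+\int_0^1\frac{(1-t)^N}{N!}\,\mathbf g^{(N+1)}(U+tV)V^{N+1}\,dt.
\end{equation}
By \cite[Props.~6.12, 6.13]{Hai}, products are bounded, and $\|\mathbf g(U)\|\le C\|g\|_{C^q}$ for $U$ and the model in bounded sets. Here $q$ is fixed, and the $C^q$-norm is taken over a fixed compact set. So \eqref{eq:taylor} shows that $U\mapsto\mathbf g(U)$ is smooth, with derivatives bounded on bounded sets. If $g$ is real analytic, then $\|g^{(j)}\|_{C^q}\le C^{j+1}j!$. The series in \eqref{eq:taylor} then converges for complex $V$ in a ball of uniform radius.

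\section{Background on Gaussian measures and Laplace integrals}\label{app:background}

\paragraph*{Borell's inequality \cite{Bor}.}
Let $\mu$ be a centred Gaussian measure on $B$ with Cameron--Martin space $\CH$. If $\Omega_0$ is compact and $\mu(\Omega_0)\ge\frac12$, then
\begin{equation}\label{eq:borell}
\mu\big(\Omega_0+\{k\in\CH:\|k\|\le t\}\big)\ge1-e^{-t^2/2},\qquad t\ge0.
\end{equation}

\paragraph*{Wiener chaos \cite{Jan}.}
If $X=\sum_nI_n(f_n)\in L^2(\mu)$ with symmetric kernels, then
\begin{equation}\label{eq:stransform}
\E[X(\xi+k)]=\sum_n\langle f_n,k^{\otimes n}\rangle,\qquad k\in\CH.
\end{equation}
If $A$ is a symmetric Hilbert--Schmidt operator with $\Id+A>0$, then
\begin{equation}\label{eq:det2}
\E\big[e^{-I_2(A)/2}\big]=\dett(\Id+A)^{-1/2}.
\end{equation}
Goodman's theorem \cite[Ch.~I, Thm.~4.6]{Kuo} states that a bounded quadratic form $q$ on $B$ restricts to a trace class form on $\CH$. Its trace is $\E[q(\xi)]$, as one sees by expanding $\xi$ in an orthonormal basis.

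\paragraph*{Determinants \cite[Thm.~9.2]{Sim}.}
The map $A\mapsto\dett(\Id+A)$ is continuous in Hilbert--Schmidt norm, and it equals $\det(\Id+A)e^{-\Tr A}$ for trace class $A$. Let $\Id+A>0$, let $A_\perp$ be the compression of $A$ to $E^\perp$, and let $S$ be the Schur complement of $\Id+A_\perp$ in $\Id+A$. The block determinant formula and continuity give
\begin{equation}\label{eq:schur}
\dett(\Id+A)=\det S\cdot\dett(\Id+A_\perp)\cdot e^{-\Tr_EA}.
\end{equation}

\paragraph*{Analytic phases \cite[Ch.~7]{AGV}.}
Let $I\ge m$ be real analytic on an $n$-dimensional analytic manifold, and let $O_0$ be a compact subset. There is an integer $q\ge1$ such that, for every smooth $\varphi$ supported in $O_0$,
\begin{equation}\label{eq:agv}
\int\varphi\,e^{-I/\eps^2}\,dx\sim e^{-m/\eps^2}\sum_{j\ge0}\eps^{j/q}\,\pi_j^\varphi(\log\eps),
\end{equation}
with polynomials $\pi_j^\varphi$ of degree less than $n$. The cited result is local; this form follows with a finite partition of unity.

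\end{document}
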